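\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}

\title[Complete translating horizontal graphs]{Bernstein and Jenkins-Serrin problems for complete translating horizontal graphs in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the structure of every complete translating soliton in $\R^3$ that is a graph in a horizontal direction, with no assumption on its entropy, growth or domain. If it is not a plane, it is asymptotic to a discrete family of parallel vertical planes, at mutual distances at least $\pi$, joined alternately by grim reapers. Apart from a single pair of planes at distance $\pi$, every such family occurs. When all distances exceed $\pi$, the positions of the grim reapers can be prescribed freely, and for finite or bounded data they determine the graph.
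\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a domain in the vertical plane $\{y=0\}$ of $\R^3$, with coordinates $(x,z)$. The horizontal graph $M=\{y=u(x,z)\}$ moves under the mean curvature flow by translation with velocity $e_z$ exactly when
\begin{equation}\label{eq}
\Div\Big(e^z\frac{\nabla u}{W}\Big)=0\quad\text{in }\Omega,\qquad W=\sqrt{1+|\nabla u|^2}.
\end{equation}
There are two basic global questions about this equation. The Bernstein problem asks for the solutions with $\Omega=\R^2$. The Jenkins-Serrin problem with purely infinite data asks for the domains $\Omega$, and the solutions, such that $|u|\to\infty$ along $\partial\Omega$. Both are part of the problem of describing the complete horizontal graphs.

For minimal graphs these questions go back to S. Bernstein and to H. Jenkins and J. Serrin \cite{JS}. For translators in $\R^3$ that are graphs in the \emph{vertical} direction, the answer is known. X.-J. Wang \cite{Wang} showed that the bowl soliton is the only entire convex one, and J. Spruck and L. Xiao \cite{SX} proved that every complete one is convex. D. Hoffman, T. Ilmanen, F. Mart\'in and B. White \cite{HIMW} finished the classification: the remaining examples are the tilted grim reapers and the $\Delta$-wings (see also \cite{BLT}). In high dimensions J. D\'avila, M. del Pino and J. Wei \cite{DPW} have found entire vertical graphs that are not convex.

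Much less is known in a horizontal direction, where the mean curvature may change sign and the entropy may be infinite. E. S. Gama, E. Heinonen, J. H. de Lira and F. Mart\'in \cite{GHLM} developed the Jenkins-Serrin theory of horizontal graphs over bounded domains. The familiar complete examples are the vertical planes, the tilted grim reapers and the pitchforks of Hoffman, Mart\'in and White \cite{HMW}, whose uniqueness is studied in \cite{MST}. C. Bao and Y. Shi \cite{BaoShi} proved a Bernstein theorem when the Gauss image lies in a compact part of an open hemisphere. Gama, Mart\'in and N. M. M\o ller \cite{GMM1,GMM2} described the wings and the limit planes of translators that lie in a slab and have finite genus and finite entropy. For the curve shortening flow, related pictures are the ancient trombones of S. Angenent and Q. You \cite{AY} and the structure theory of \cite{CSSZ}, again with finite entropy.

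Here we treat all complete solutions of \eqref{eq}, with no further hypothesis. We prove the following.
\begin{enumerate}[(1)]
\item (Theorem \ref{structure}.) A complete horizontal graph that is not a plane determines a set $X\subset\R$ of \emph{walls}, at mutual distances at least $\pi$. Its domain is the vertical strip, half-plane or plane spanned by $X$, and $M-te_z$ converges to the planes $\{x=x_i\}$, $x_i\in X$, as $t\to+\infty$. Between consecutive walls $M$ is asymptotic to a grim reaper, and these open alternately towards $y=+\infty$ and $y=-\infty$. If the gap is wider than $\pi$, the grim reaper is tilted and has a definite position, its \emph{phase}.
\item (Theorems \ref{existence} and \ref{borderline}.) Every such set $X$ with at least two points occurs, except a single pair at distance $\pi$. If all gaps are wider than $\pi$, all phases can be prescribed arbitrarily, with no growth condition.
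\item (Theorem \ref{uniqueness}.) Walls and phases determine the graph, up to the choice of which way the first grim reaper opens, when the data are of bounded type. This includes every finite set $X$ with gaps wider than $\pi$.
\end{enumerate}
Thus Bernstein's theorem fails for \eqref{eq}, for an infinite-dimensional family of entire solutions, and every failure is of the kind described in (1). We also obtain the exact list of domains that carry complete graphs. We do not prove uniqueness when a gap is exactly $\pi$ or when the data are not of bounded type.

The proofs use the conjugate, or flux, function of Jenkins and Serrin. For \eqref{eq} it is $1$-Lipschitz for a flat metric, and it solves a Lorentzian equation as in Calabi's duality. Its degeneration along straight lines is familiar from the work of R. Bartnik and L. Simon \cite{BS} and of L. Mazet \cite{Maz}. The main new step is Proposition \ref{wall}. It says that a region where the flux function exceeds that of a grim reaper always produces a wall, at a fixed position. This is an elliptic substitute for H. Matano's zero number argument \cite{Mat}, and it takes the place of the monotonicity formula, which is not available for infinite entropy. We start it with a tangency argument of Rad\'o type; compare \cite{HMW2}. The uniqueness proof ends with an energy argument in the manner of P. Collin and R. Krust \cite{CK}.

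Section \ref{prelim} fixes the notation, and Section \ref{local} contains the local estimates. The structure theorem is proved in Section \ref{sec-structure}, and existence and uniqueness in Section \ref{sec-exist}. Section \ref{examples} gives examples and consequences.

\section{Preliminaries}\label{prelim}

\subsection{Translating solitons}
We orient the graph $M$ of a solution of \eqref{eq} by
\[
N=(N^x,N^y,N^z)=(-u_x,1,-u_z)/W,
\]
and we regard $N$ also as a function on $\Omega$. A solution is \emph{complete} if $M$ is. Domains are connected.

The surface $M$ is minimal for Ilmanen's metric $e^z(dx^2+dy^2+dz^2)$ \cite{Ilm}. It is stable, since $N^y$ gives a positive Jacobi field. Vertical translations are homotheties of this metric, so Schoen's estimate \cite{Sch} gives a universal constant $C$ with
\begin{equation}\label{curv}
|A|\le C/\min\{1,\dist_M(\cdot,\partial M)\}.
\end{equation}
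We use two standard consequences.
\begin{enumerate}[(A)]
\item If $N^y(p)\ge\varepsilon$ and the point of $M$ over $p$ is at distance at least $1$ from $\partial M$, then $u$ is defined, with bounded derivatives, on a disc about $p$. The radius and the bounds depend only on $\varepsilon$.
\item Let $u_n$ be solutions and $p_n\to p$, and assume that the distance from the point over $p_n$ to $\partial M_n$ tends to infinity. Then a subsequence of the pointed surfaces $M_n-u_n(p_n)e_y$ converges smoothly to a complete translator with $N^y\ge0$. By the maximum principle, either $N^y>0$ and the limit is a complete graph, or $N^y\equiv0$. In the second case the limit is a cylinder $\gamma\times\R e_y$, where $\gamma\ni p$ is a vertical line or a grim reaper curve $z=z_0-\log\sin(x-x_0)$.
\end{enumerate}

\subsection{Conformal geometry and the flux function}
The metric $g_*=e^{2z}(dx^2+dz^2)$ is flat. On a strip $x_0<x<x_0+\pi$, the coordinates
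\[
(\xi,\zeta)=e^z\big(\cos(x-x_0),\sin(x-x_0)\big)
\]
identify it with the Euclidean half-plane $\{\zeta>0\}$. Its geodesics are the vertical lines and the grim reaper curves; these are the $f$-geodesics of \cite{GHLM}. The grim reaper curves that span this strip are the lines $\{\zeta=\text{const}\}$.

By \eqref{eq}, on a simply connected domain there is a \emph{flux function} $\psi$ with
\begin{equation}\label{flux}
\psi_z=e^zu_x/W=-e^zN^x,\qquad \psi_x=-e^zu_z/W=e^zN^z .
\end{equation}
Its gradient is tangent to the level curves of $u$ and has $g_*$-norm $\sqrt{1-(N^y)^2}<1$. So in the second case of (B), a limit of flux functions is, up to sign, a $g_*$-arclength parameter along $\gamma$. Moreover
\begin{equation}\label{dual}
\Div\Big(\frac{e^{-z}\nabla\psi}{\sqrt{1-e^{-2z}|\nabla\psi|^2}}\Big)=0 .
\end{equation}
This equation is elliptic and does not involve $\psi$ itself, so differences of solutions satisfy the strong maximum principle. The flux function of $u(x,z+t)$ is $e^{-t}\psi(x,z+t)$. Those of $-u$ and $u(-x,z)$ are $-\psi$ and $-\psi(-x,z)$. The words ``by symmetry'' refer to these two reflections.

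\begin{Lemma}\label{null}
Let $\psi$ be $1$-Lipschitz on a horizontal strip of the $(\xi,\zeta)$-plane. If $\psi=\pm\xi+c$ on one horizontal line of the strip, then $\psi=\pm\xi+c$ on the whole strip.
\end{Lemma}
\begin{proof}
Compare the value at a given point with the values at the points $(\xi',\zeta_0)$ of the line, and let $\xi'\to\pm\infty$.
\end{proof}

\subsection{Grim reapers}
For an interval $I=(a,b)$ with $|I|\ge\pi$, put $k=\pi/|I|$ and
\[
F_I(x)=-\cos k(x-a),\qquad \psi_I=e^zF_I .
\]
We extend $F_I$ by $-1$ to the left of $I$ and by $1$ to its right. If $|I|>\pi$, then on $I\times\R$ the function $\psi_I$ is the flux function of the tilted grim reaper
\[
G_I(x,z)=-\frac{1}{\sqrt{1-k^2}}\Big(kz+\frac1k\log\sin k(x-a)\Big),
\]
which is a complete solution equal to $+\infty$ on both sides of the strip.

\section{Local theory}\label{local}

\subsection{Straight line lemma}

\begin{Lemma}[Straight line lemma]\label{domain}
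The domain of a complete solution is $J\times\R$ for an open interval $J$. At a finite endpoint of $J$ we have $|u|\to\infty$, and $N$ tends to $e_x$ or to $-e_x$, locally uniformly in $z$.
\end{Lemma}
\begin{proof}
Let $p_n\to p\in\partial\Omega$. By (A), $N^y(p_n)\to0$, so (B) gives a complete geodesic $\gamma$ through $p$. Every point of $\gamma$ is a limit of points where $N^y\to0$, and therefore $\gamma\subset\partial\Omega$. Two such geodesics cannot cross, because $\Omega$ lies on one side of each.

Suppose that one of them is a grim reaper curve $\{\zeta=\zeta_0\}$. All boundary geodesics that meet the corresponding half-plane are then parallel to it. Hence $\Omega$ contains a strip with $\{\zeta=\zeta_0\}$ as one side. On this strip $\psi$ is $1$-Lipschitz, and it equals $\pm\xi+c$ on that side. By Lemma \ref{null} its gradient has norm $1$, which is impossible.

So $\partial\Omega$ consists of vertical lines, and (B) gives the behaviour of $N$ there. In particular $u$ is monotone in $x$ near the boundary, and completeness gives $|u|\to\infty$.
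\end{proof}

From now on, a solution is either complete, or is defined and smooth on a half-plane $\{z\le t\}$, in which case $J=\R$. We normalize the flux function and define $F$ by
\[
\psi(x,z)=\int_{-\infty}^ze^s\frac{u_x}{W}(x,s)\,ds,\qquad F=e^{-z}\psi .
\]
Then $|F|<1$ over $J$, and $|F_x|\le1$. Over a finite endpoint of $J$ we have $F\equiv1$ or $F\equiv-1$, and we extend $F$ beyond that endpoint by the same constant. The extended $\psi$ is $1$-Lipschitz for $g_*$.

\subsection{Maximum principle}

\begin{Lemma}[Maximum principle]\label{max}
Let $|I|>\pi$.
\begin{enumerate}[(i)]
\item Let $(a,b)\subset I\cap J$ and $c\ge0$. If $\psi\le\psi_I+c$ on the sides and the top of $[a,b]\times(-\infty,t]$, then this holds in the whole half-strip.
\item If $\bar I\subset J$ and $u\le G_I+c$ on $I\times\{t\}$, then $u\le G_I+c$ on $I\times(-\infty,t]$.
\item Let $p\in I\times\R$. Let $\psi_n$ be flux functions of complete solutions defined on a fixed neighbourhood of $p$, converging uniformly there to $\psi'$. If $\psi'\le\psi_I$ near $p$, with equality at $p$, then $\psi'=\psi_I$ near $p$.
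\end{enumerate}
\end{Lemma}
\begin{proof}
Part (i) holds because both functions tend to $0$ as $z\to-\infty$.

For (ii), test the difference of the two equations with $\min\{(u-G_I-c)_+,1\}$. This function vanishes near the sides and on the top, and the boundary term at height $z$ is $O(e^z)$ as $z\to-\infty$. Since $p\mapsto p/\sqrt{1+|p|^2}$ is strictly monotone, the test function is constant, hence zero.

For (iii), the functions $\psi_n-\psi_I-|\cdot-p|^2$ have local maxima at points $p_n\to p$. There $\nabla\psi_n\to\nabla\psi_I(p)$, so $N^y(p_n)$ stays away from $0$. By (A) the convergence is smooth near $p$, and the strong maximum principle applies.
\end{proof}

\subsection{Gradient and flux estimates}
Let $\Phi(x)$ be a $C^{1,1}$ function with $|\Phi''|\le1$ and $\Phi^2+\Phi'^2\le1$. We put
\[
N_\Phi=\big(-\Phi,\sqrt{1-\Phi^2-\Phi'^2},\Phi'\big).
\]
For $\Phi=F_I$ and $|I|>\pi$, this is the normal of $G_I$.

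\begin{Lemma}[Gradient estimate]\label{gradient}
If $|F-\Phi|\le\varepsilon$ at all points of the domain within distance $1$ of $p$, then $|N(p)-N_\Phi(p)|\le C\varepsilon^{1/8}$. The constant depends only on a lower bound for the distance to $\partial M$.
\end{Lemma}
\begin{proof}
We may assume that $p$ has height $0$. Put $\phi=e^z\Phi$, and view $\psi$ and $\phi$ as functions on $\R^3$ independent of $y$. By \eqref{curv} and \eqref{flux}, their restrictions to $M$ have bounded Hessians. Interpolation on $M$ shows that the part of $V=\nabla\psi(p)-\nabla\phi(p)$ tangent to $M$ is $O(\sqrt\varepsilon)$. Now $V\perp e_y$, and $\nabla\psi$ is tangent to $M$. So
\[
|V|N^y\le C\sqrt\varepsilon,\qquad |\langle V,\nabla\psi\rangle|\le C\sqrt\varepsilon .
\]
Expanding $|\nabla\psi-V|^2\le1$ gives $|V|^2\le (N^y)^2+C\sqrt\varepsilon$. Multiplying by $|V|^2$ we obtain $|V|\le C\varepsilon^{1/4}$. This controls $N^x$ and $N^z$, and hence $N^y$.
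\end{proof}

The next lemma is a quantitative form of the flux lemma of \cite{JS}.

\begin{Lemma}[Flux estimate]\label{fluxest}
Assume that $[b-\eta,b+\eta]\subset J$, and that $u(b-\eta,z)\le y_0-1$ and $u(b+\eta,z)\ge y_0+1$ for $z_1\le z\le z_2$. Then
\[
1-F(b,z_2)\le 2e^{z_1-z_2}+5\eta .
\]
\end{Lemma}
\begin{proof}
Let $\tilde u$ be $u-y_0$ truncated to $[-1,1]$, and let $R=[b-\eta,b+\eta]\times[z_1,z_2]$. Then
\[
\int_Re^z\frac{\langle\nabla u,\nabla\tilde u\rangle}{W}\ge\int_Re^z(|\nabla\tilde u|-1)\ge(2-2\eta)(e^{z_2}-e^{z_1}).
\]
By the divergence theorem and \eqref{flux}, the left side is at most $2\psi(b,z_2)-2\psi(b,z_1)+8\eta e^{z_2}$. Finally, $\psi(b,z_1)\ge-e^{z_1}$.
\end{proof}

\begin{Lemma}\label{rate}
Let $I\subset J$ with $|I|\ge\pi$, let $0<\gamma\le1$, and assume that $|F-F_I|\le Ke^{-\gamma z}$ on $\partial I\times(-\infty,t)$. Assume also that either $t<\infty$ and the same bound holds on $I\times\{t\}$, or $t=\infty$ and $F\to F_I$ uniformly on $I$. Then
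\[
|F-F_I|\le Ce^{-\gamma z/4}\quad\text{on }I\times(-\infty,t),
\]
where $C$ depends only on $K$, $\gamma$ and an upper bound for $|I|$.
\end{Lemma}
\begin{proof}
Write $I=(a,b)$, and let $I'=(a-2\eta,b-\eta)$ with $0<\eta\le1$. On $[a,b-\eta]$ we have $c\eta^2\le F_{I'}-F_I\le C\eta$. On the side $x=b-\eta$ we have $\psi\le\psi_{I'}$. On the side $x=a$, and on the top,
\[
\psi-\psi_{I'}\le\sup_ze^z(Ke^{-\gamma z}-c\eta^2)\le C\eta^{-2/\gamma}.
\]
If $t=\infty$, any sufficiently large height serves as the top. Lemma \ref{max} (i) gives $F\le F_I+C\eta+C\eta^{-2/\gamma}e^{-z}$, and this is trivially true on $[b-\eta,b]$. For $z\ge0$ take $\eta=e^{-\gamma z/4}$. The lower bound follows by symmetry, and for $z\le0$ there is nothing to prove.
\end{proof}

\subsection{Almost vertical sheets}
A part of $M$ where $N$ is close to $\pm e_x$ can be written as $x=w(y,z)$, and then
\begin{equation}\label{weq}
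a^{ij}(\nabla w)\,w_{ij}+w_z=0,\qquad a^{ij}(p)=\delta_{ij}-\frac{p_ip_j}{1+|p|^2}.
\end{equation}
If $M$ is complete, then $\nabla^2w$ is bounded by a universal constant, by \eqref{curv}.

\begin{Lemma}[Sheet lemma]\label{sheet}
For $\alpha\in(0,1)$ let $\mathcal C=\{|y|\le\alpha z\}$. There are $\varepsilon_0,\kappa,C>0$, depending only on $\alpha$, with the following property. Let $D\ne\R^2$ be a non-empty open set with $D+\mathcal C\subset D$. Let $w\colon D\to\R$ describe a part of a complete horizontal graph. Assume that $|\nabla w|\le\varepsilon_0$, and that $\nabla w\to0$ at infinity in every translate of $\mathcal C$ contained in $D$. Then there is $x^*\in\R$ such that
\[
|w-x^*|+|\nabla w|\le Ce^{-\kappa d},\qquad d=\dist(\cdot,\partial D).
\]
\end{Lemma}
\begin{proof}
Each first derivative $\omega$ of $w$ satisfies $a^{ij}\omega_{ij}+\omega_z+b^i\omega_i=0$ with $|b|\le C\varepsilon_0$. If $\varepsilon_0$ is small, the functions $e^{-\alpha(\alpha z\pm y)/4}$ are supersolutions of this equation.

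Given $Q\in D$, move the origin to $Q-\frac12d(Q)e_z$, so that $\mathcal C\subset D$. The sum of the two supersolutions is at least $1$ on $\partial\mathcal C$. The maximum principle in $\mathcal C$ gives $|\omega(Q)|\le2\varepsilon_0e^{-\alpha^2d(Q)/8}$.

Since $D+\mathcal C\subset D$, we have $d(Q+se_z)\ge d(Q)+\alpha s/2$. So $w$ has a limit along the vertical ray from $Q$, and it differs from $w(Q)$ by at most $Ce^{-\kappa d(Q)}$. The limit is the same for all rays, because $d\to\infty$ on the horizontal segments between two of them.
\end{proof}

\subsection{Compactness}
For any sequence of solutions, a subsequence of the functions $F_n$ converges locally uniformly. We call a vertical line \emph{null} for the limit $F$ if $|F|\equiv1$ on it.

\begin{Proposition}[Compactness]\label{compact}
Let $u_n$ be solutions that are complete, or defined on $\{z\le t_n\}$ with $t_n\to\infty$. Assume that $F_n\to F$. Let $J$ be a maximal open interval over which there is no null line, and assume that $|J|>\pi$. Then, for $p_0\in J\times\R$, the functions $u_n-u_n(p_0)$ converge smoothly to a complete solution over $J\times\R$, with flux function $e^zF$.
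\end{Proposition}
\begin{proof}
A compact subinterval of $J$ lies in $J_n$ for large $n$, since otherwise it would carry a null line. Suppose that $N^y(p_n)\to0$ along a subsequence, with $p_n\to p\in J\times\R$. By (B), $e^zF$ is an arclength parameter on a complete geodesic through $p$. If this geodesic is vertical, it is null. If it is a grim reaper curve, Lemma \ref{null} shows that its two asymptotes are null, and then $|J|\le\pi$. Both cases are excluded.

So the gradients are locally bounded over $J$. By (B), a subsequence converges to a complete solution whose domain contains $J\times\R$. The domain is not larger, since it contains no null line. The limit is determined by $F$, so the whole sequence converges.
\end{proof}

\section{Structure of complete horizontal graphs}\label{sec-structure}

In this section $u$ is a complete solution over $J\times\R$.

\begin{Definition}[Walls]
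Let $X^\pm$ be the set of $x\in\bar J$ such that $F(x,z)\to\pm1$ as $z\to+\infty$. The points of $X=X^+\cup X^-$ are the \emph{walls} of $u$, and $\pm$ is their \emph{sign}. The components of $J\setminus X$ are the \emph{gaps}.
\end{Definition}

The sets $X^\pm$ are closed, and $X$ contains the finite endpoints of $J$. Two points at height $z$ whose abscissas differ by $\theta<\pi$ are at $g_*$-distance $2e^z\sin(\theta/2)$. Hence
\begin{equation}\label{sep}
\dist(X^+,X^-)\ge\pi .
\end{equation}

\subsection{Existence of walls}

\begin{Proposition}\label{wall}
Let $|I|>\pi$ and $c>0$. Let $P$ be a non-empty open set with $\bar P\subset(I\cap J)\times\R$, such that $\psi>\psi_I+c$ in $P$ and $\psi=\psi_I+c$ on $\partial P$. Then there is $x^*\in X^+$ with $(x^*,z)\in P$ for all large $z$.
\end{Proposition}
\begin{proof}
Let $\beta$ be the right endpoint of $I$. On $\bar P$ we have $\psi_I\le\psi-c<e^z$. So there is a continuous function $s\ge0$ on $\bar P$ with
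\[
\psi(x,z)-c=\psi_I\big(x+s(x,z),z\big),\qquad x+s<\beta .
\]
It is positive in $P$ and zero on $\partial P$. Also $2e^z>c$ on $\bar P$, so $\bar P\cap\{z\le t\}$ is compact.

Near a local maximum of $s$ in $P$, with value $s_0$, the function $\psi-c$ touches the solution $\psi_I(\cdot+s_0,\cdot)$ from below. Hence $s$ is constant near that point. It follows that, for large $t$, the maximum $m(t)$ of $s$ on $\bar P\cap\{z\le t\}$ is attained at height $t$. As $t\to\infty$, $m(t)$ increases to some $s^*>0$. Put
\[
x^*=\beta-s^*,\qquad \psi^*=\psi_I(\cdot+s^*,\cdot).
\]

Take any sequence $t_n\to\infty$, and points $(x_n,t_n)\in P$ where $s=m(t_n)$. After passing to a subsequence, $x_n\to\bar x\le x^*$ and $e^{-t_n}\psi(x,z+t_n)\to\psi'$ locally uniformly. Moreover $\psi'(\bar x,0)=\psi^*(\bar x,0)$.

Let $S=[\bar x,x']\times\{0\}$ be the longest segment with $x'\le x^*$ on which $\psi'=\psi^*$. On $S$ we have $\psi^*>\psi_I$. So $\psi'>\psi_I$ on a compact connected neighbourhood $U$ of $S$. For large $n$, the set $U+t_ne_z$ meets $P$, and $\psi>\psi_I+c$ on it. It cannot meet $\partial P$, so it lies in $P$. Since $s\le s^*$ on $P$, we conclude that $\psi'\le\psi^*$ on $U$.

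If $x'<x^*$, then Lemma \ref{max} (iii) at $(x',0)$ extends the segment. Therefore $x'=x^*$. This gives $F(x^*,t_n)\to\psi^*(x^*,0)=1$ and $(x^*,t_n)\in P$ for large $n$. The number $x^*$ does not depend on the sequence $t_n$, and the proposition follows.
\end{proof}

\begin{Corollary}\label{nowall}
Let $|I|>\pi$, and let $(a,b)\subset I\cap J$ contain no point of $X^+$. Let $c\in[0,\infty]$ be the supremum of $\psi-\psi_I$ on the lines $x=a$ and $x=b$. Then $\psi\le\psi_I+c$ on $[a,b]\times\R$.
\end{Corollary}
\begin{proof}
Otherwise Proposition \ref{wall} applies to $\{\psi>\psi_I+c'\}\cap([a,b]\times\R)$ for some $c'>c$.
\end{proof}

\begin{Corollary}\label{onewall}
If $M$ is not a plane, then $X\neq\varnothing$.
\end{Corollary}
\begin{proof}
We may assume that $J=\R$. If $u_z\equiv0$, then \eqref{eq} shows that $u$ is affine. So, by symmetry, there is a point $p$ with $N^z(p)>0$. Put $k=N^z/\sqrt{1-(N^x)^2}\in(0,1)$ at $p$. A suitably placed interval $I$ of length $\pi/k$ then satisfies $p\in I\times\R$ and $\nabla\psi_I(p)=\nabla\psi(p)$. Let $h=\psi-\psi_I$ on $\bar I\times\R$, and let $c=h(p)$. Replacing $u$ by $u(-x,z)$ if necessary, we may assume that $c\ge0$.

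On the right side of the strip, $h=\psi-e^z<0$. On the left side, $h=\psi+e^z$ is positive and increasing. In particular $h$ is not constant. It is analytic in the open strip, and it solves a linear elliptic equation without zeroth order term. Since $p$ is a critical point, a neighbourhood of $p$ is divided into at least four sectors on which $h-c$ has alternating signs.

Two positive sectors cannot lie in the same component of $\{h>c\}$. If they did, a Jordan curve through $p$ on which $h\ge c$ would enclose a negative sector, against the maximum principle. At most one component of $\{h>c\}$ meets the sides of the strip. So some component $P_0$ does not. Apply Proposition \ref{wall} to $P_0\cap\{h>c'\}$, with $c'$ slightly larger than $c$.
\end{proof}

\subsection{The structure theorem}

\begin{Theorem}[Structure]\label{structure}
Let $u$ be a complete solution of \eqref{eq} whose graph $M$ is not a plane. Then its walls form a finite or infinite increasing sequence $(x_i)$ with at least two terms. Their signs $\sigma_i$ alternate, and every gap $I_i=(x_{i-1},x_i)$ has length at least $\pi$. Moreover:
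\begin{enumerate}[(a)]
\item The domain of $u$ is $J\times\R$, where $J$ is the interior of the convex hull of $X$, and $|J|>\pi$.
\item As $t\to+\infty$, $M-te_z$ converges smoothly, with multiplicity one, to the union of the planes $\{x=x_i\}$.
\item If $|I_i|>\pi$, there is a number $c_i$ such that $u-\sigma_iG_{I_i}\to c_i$ as $z\to+\infty$, exponentially fast on compact subsets of $I_i$.
\item If $|I_i|=\pi$, then $\sigma_iu_z\to-\infty$ as $z\to+\infty$, and $N$ converges to the normal of the untilted grim reaper cylinder spanning $I_i$, uniformly on compact subsets of $I_i$.
\end{enumerate}
\end{Theorem}

We call $c_i$ the \emph{phase} of the gap $I_i$. We write $F_i=\sigma_iF_{I_i}$ and $G_i=G_{I_i}$.

\begin{proof}
\textbf{Step 1: $F$ converges as $z\to+\infty$.}
Let $a\in X^-$, and let $(a,b)\subset J$ contain no point of $X^+$.

Suppose first that $b\in X^+$. Apply Corollary \ref{nowall} with $I=(a-\eta,b)$, which is longer than $\pi$ by \eqref{sep}. The constant $c$ is finite, because $F_I(a)>-1$ and $F_I(b)=1$. Letting $z\to\infty$ and then $\eta\to0$, we get $\limsup F\le F_{(a,b)}$, uniformly on $[a,b]$. If $(a,b)$ is a gap, the opposite inequality holds by symmetry.

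Suppose next that $b\in X^-$ or $b=+\infty$. Take $I=(a-\varepsilon R,a+R)$, so that $F_I(a)=-\cos\frac{\pi\varepsilon}{1+\varepsilon}$ does not depend on $R$. If $b$ is finite, apply the corollary on $[a,b]$ with $R$ large. If $b=+\infty$, apply it on $[a,a+R]$; the constant $c$ is then independent of $R$, and letting $R\to\infty$ gives $F\le-\cos\frac{\pi\varepsilon}{1+\varepsilon}+ce^{-z}$ on $[a,\infty)$. In both cases $\varepsilon$ is arbitrary, so $F\to-1$ uniformly on $(a,b)$.

By Corollary \ref{onewall}, every gap has a wall as an endpoint. The two cases and their symmetric versions therefore show that every gap is bounded, that its endpoints are walls of opposite signs, and that its length is at least $\pi$. The rest of $\bar J$ consists of closed intervals contained in $X^+$ or in $X^-$, which we call \emph{blocks}. On each gap and on each block, $F$ converges uniformly to a function $F_X$, equal to $\pm F_I$ on a gap $I$ and to $\pm1$ on a block. This function is $C^{1,1}$. By Lemma \ref{gradient}, $N$ converges to $N_X:=N_{F_X}$, uniformly over any finite union of gaps and blocks.

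In a gap $I$ with $F_X=\sigma F_I$ and $k=\pi/|I|$, it follows that
\begin{equation}\label{speed}
\sigma u_z\to-k/\sqrt{1-k^2}\in[-\infty,-k)
\end{equation}
locally uniformly. This proves (d).

\smallskip
\textbf{Step 2: every block is a point.}
Let $B\subset X^+$ be a block. Choose $\alpha\in(0,1)$ with $3\alpha\le\pi/|I|$ for each gap $I$ adjacent to $B$, and let $\varepsilon_0$ be given by Lemma \ref{sheet}. Let $B_\eta=\{x\in J:\dist(x,B)<\eta\}$. Choose first $\eta$ small and then $z_1$ large, so that for $z\ge z_1$:
\begin{itemize}
\item $|N+e_x|\le\varepsilon_0/2$ over $B_\eta$;
\item $u_z\le-2\alpha$ at the left end of $B_\eta$, if that end lies in a gap;
\item $u_z\ge2\alpha$ at the right end of $B_\eta$, if that end lies in a gap.
\end{itemize}
Then $u(\cdot,z)$ is increasing on $B_\eta$. At an end of $B_\eta$ that is also an end of $J$, it tends to $\pm\infty$, by Lemma \ref{domain} or because $u_x\ge1$. So the part of $M$ over $B_\eta\times(z_1,\infty)$ is a graph $x=w(y,z)$, with $|\nabla w|\le\varepsilon_0$, over a set $D$ satisfying $D+\mathcal C\subset D$.

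By \eqref{speed}, for fixed $x$ in an adjacent gap, the point $(u(x,z),z)$ eventually leaves any translate of $\mathcal C$. Hence $\dist(w,B)\to0$ at infinity in such a cone, and so $\nabla w\to0$ there. Lemma \ref{sheet} now gives $x^*$ with
\begin{equation}\label{sheetest}
|w-x^*|+|\nabla w|\le Ce^{-\kappa d}.
\end{equation}

Fix $x\in B\cap J$. From the form of $N_X$ we have $|\nabla w|\le C\dist(w,B)+o(1)$ as $z\to\infty$. By Gronwall's inequality, $\dist(w,B)$ cannot grow from $0$ to $\eta$ along a segment of bounded length at large height. So $d\to\infty$ at the points $(u(x,z),z)$, and \eqref{sheetest} gives $x=x^*$. Thus $B\cap J$ has at most one point, and $B$ is a point.

Consequently $X$ is discrete, its signs alternate, and $\bar J$ is its convex hull. Part (b) follows from \eqref{speed} and \eqref{sheetest}. If $J$ were a single gap of length $\pi$, the Lipschitz bound and the boundary values would force $\psi=\pm\xi$, which is not a flux function. This proves (a).

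\smallskip
\textbf{Step 3: exponential decay at the walls.}
We prove a quantitative statement that will be needed again.

\smallskip
\noindent\emph{Claim. Let $x_i\in J$ be a wall whose adjacent gaps have length at most $L$. There are $\delta,\gamma,C>0$, depending only on $L$, such that if $|F-F_X|\le\delta$ on $[x_{i-1},x_{i+1}]\times[z_0,\infty)$, then}
\begin{equation}\label{wallrate}
1-\sigma_iF(x_i,z)\le Ce^{-\gamma(z-z_0)} .
\end{equation}

Assume that $\sigma_i=1$. In Step 2 the numbers $\alpha$ and $\eta$ depend only on $L$. By Lemma \ref{gradient}, we may take $z_1=z_0+1$ if $\delta$ is small. Let $y_0=u(x_i,z_1)$. For $|y-y_0|\le1$ and $z\ge z_0+C$, the point $(y,z)$ lies in $D$ and has $d\ge c(z-z_0)$. So $|w(y,z)-x_i|\le Ce^{-c(z-z_0)}$ there. Lemma \ref{fluxest}, applied between the heights $(z+z_0)/2$ and $z$, gives \eqref{wallrate}.

\smallskip
\textbf{Step 4: phases.}
By Step 1, the claim applies to every interior wall for some $z_0$. At an endpoint of $J$ we have $\sigma_iF\equiv1$. Lemmas \ref{rate} and \ref{gradient} give, for some $\gamma>0$,
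\begin{equation}\label{exp}
|F-F_X|+|N-N_X|\le Ce^{-\gamma z}\quad\text{on }I_i\times\R .
\end{equation}
Let $|I_i|>\pi$. At distance at least $\eta$ from $\partial I_i$ we have $N_X^y\ge c\eta$. So there $|\nabla u-\sigma_i\nabla G_i|\le C\eta^{-2}e^{-\gamma z}$, provided that $\eta\ge Ce^{-\gamma z}$. Integrating, we find a constant $c_i$ with
\begin{equation}\label{phase}
|u-\sigma_iG_i-c_i|\le C\eta^{-2}e^{-\gamma z}
\end{equation}
on the same set. This proves (c).
\end{proof}

\begin{Proposition}[Barriers]\label{barrier}
If $|I_i|>\pi$, then
\begin{equation}\label{bar}
\sigma_i(u-c_i)\le G_i\quad\text{on }I_i\times\R .
\end{equation}
\end{Proposition}
\begin{proof}
Assume that $\sigma_i=1$. For large $t$ let $\eta=e^{-\gamma t/3}$ and $I'=(x_{i-1}+\eta,x_i-\eta)$. On $I'\times\{t\}$ the explicit formula gives $G_i\le G_{I'}+C\eta t$. So \eqref{phase} yields $u\le G_{I'}+c_i+o(1)$ there. By Lemma \ref{max} (ii) the same inequality holds for $z\le t$. Let $t\to\infty$.
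\end{proof}

\section{Existence and uniqueness}\label{sec-exist}

In this section $X=(x_i)$ is a finite or infinite increasing sequence with at least two terms, with gaps $I_i=(x_{i-1},x_i)$ and alternating signs $\sigma_i$. We denote by $m_i$ the midpoint of $I_i$. Given phases $c_i$, we put $\ell_i=\sigma_i(c_{i+1}-c_i)$ for each interior wall $x_i$.

\begin{Lemma}\label{longwall}
Let $\pi+\delta\le|I_i|,|I_{i+1}|\le1/\delta$ and $\ell_i\ge-1/\delta$. Let $u$ be a solution, defined at least on $(x_{i-1},x_{i+1})\times(-\infty,t)$, that satisfies \eqref{bar} there on both gaps. Then
\[
1-\sigma_iF(x_i,z)\le Ce^{-\gamma z}\quad\text{for }z<t,
\]
with $C$ and $\gamma$ depending only on $\delta$. Moreover, for each $z_1$, the supremum of the left side over $z_1\le z<t$ is bounded by a quantity that depends only on $\delta$, $z_1$ and $\ell_i$, and tends to $0$ as $\ell_i\to+\infty$.
\end{Lemma}
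\begin{proof}
Let $\sigma_i=1$ and $y_0=(c_i+c_{i+1})/2$. For small $\eta$, \eqref{bar} gives
\[
\pm\big(u(x_i\pm\eta,z)-y_0\big)\ge \ell_i/2+cz_+-Cz_--C|\log\eta| ,
\]
where $z_\pm=\max\{\pm z,0\}$. For the first assertion, apply Lemma \ref{fluxest} between the heights $z/2$ and $z$, with $\eta=e^{-\gamma z}$ and $\gamma$ small. For the second, apply it between $z_1-K$ and $z$, with $K$ large and $\eta$ small, both fixed.
\end{proof}

\begin{Theorem}[Existence]\label{existence}
Assume that all gaps of $X$ are longer than $\pi$, and let $c_i$ be arbitrary real numbers. Then there is a complete solution of \eqref{eq} with walls $X$, signs $\sigma_i$ and phases $c_i$.
\end{Theorem}
\begin{proof}
\textbf{Step 1: approximate solutions.}
If $X$ is bounded on one side, continue it on that side by auxiliary gaps of length $2\pi$, with alternating signs. At stage $n$ we give an auxiliary gap $I_i$ the phase $c_i=-\sigma_in$.

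Choose $\varphi_n\in C_c^\infty(\R)$ such that, for $|i|\le n$, we have $\sigma_i(\varphi_n-c_i)\le G_i(\cdot,n)$ on $I_i$, with equality at distance at least $e^{-n}$ from $\partial I_i$. For large $K$, the functions $\varphi_n(x)\pm K(n-z)$ are a supersolution and a subsolution of \eqref{eq} on $\{z\le n\}$, and constants are solutions. Perron's method and boundary regularity (see \cite{GT} and \cite[Section 3]{GHLM}) give a bounded solution $u_n$, smooth on $\{z\le n\}$, with $u_n(\cdot,n)=\varphi_n$. The function $G_i$ tends to $+\infty$ at the sides of its strip and as $z\to-\infty$. So $u_n$ satisfies \eqref{bar} for $|i|\le n$ and $z\le n$.

\smallskip
\textbf{Step 2: uniform estimates.}
Fix an original gap $I_i$, say with $\sigma_i=1$. The constants below are independent of $n$. We write $F^n$ for the function $F$ of $u_n$. Lemma \ref{longwall} gives $|F^n-F_i|\le Ce^{-\gamma z}$ on both sides of $I_i$.

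On the part of $I_i\times\{n\}$ where $\varphi_n=G_i+c_i$, we have $\partial_xu_n=\partial_xG_i$ and, by \eqref{bar}, $\partial_zu_n\ge\partial_zG_i$. By \eqref{flux}, $F^n-F_i$ is non-increasing in $x$ there. It is $O(e^{-\gamma n})$ at both ends, so it is $O(e^{-\gamma n})$ on all of $I_i\times\{n\}$. Lemma \ref{rate} now gives, with a smaller $\gamma$,
\begin{equation}\label{Fn}
|F^n-F_i|\le Ce^{-\gamma z}\quad\text{on }I_i\times(-\infty,n].
\end{equation}
Let $v_n(z)=(u_n-G_i-c_i)(m_i,z)$. Decrease $\gamma$ again. By Lemma \ref{gradient}, there is $z_*$ such that $|v_n'|\le Ce^{-\gamma z}$ on $[z_*,n-1]$. By the same lemma, for each fixed $\tau\in(0,1)$, $v_n'\to0$ uniformly on $[n-1,n-\tau]$.

It remains to control $v_n$ near the top. Place the bowl soliton so that it meets $\{z=n\}$ in a circle of small radius $\rho$ centred at $(m_i,y,n)$. Its cap below that plane is compact, of some depth $\tau(\rho)$, and $\tau(\rho)\to0$ as $\rho\to0$. Slide the cap from $y=-\infty$ to $y=\varphi_n(m_i)-\rho$. During this motion its boundary does not cross the boundary of the graph. The cap cannot touch the graph at an interior point, because by analyticity the graph would then contain the tip of the bowl, where $N^y=0$. Hence $u_n(m_i,n-\tau)\ge\varphi_n(m_i)-\rho$. With \eqref{bar}, this gives $|v_n(n-\tau)|\le\rho+C\tau$. Since $\rho$ is arbitrary,
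\begin{equation}\label{vn}
\limsup_{n\to\infty}|v_n(z)|\le Ce^{-\gamma z}\quad\text{for }z\ge z_* .
\end{equation}

\smallskip
\textbf{Step 3: the limit.}
Pass to a subsequence such that $F^n\to F$ and such that $u_n(m_i,z_*)$ converges for each original gap. By \eqref{Fn}, there is no null line over an original gap. At an extreme point of $X$ we have $\ell_i\to+\infty$, so the line over it is null, by Lemma \ref{longwall}. By Proposition \ref{compact}, $u_n$ converges to a complete solution on each of the strips into which the null lines divide the convex hull of $X$.

Suppose that the line over an interior wall $x_i$ is null, say with $\sigma_i=1$. Then $F\equiv1$ on it. By Lemma \ref{domain}, the limit of $u_n$ tends to $+\infty$ as $x\uparrow x_i$ and to $-\infty$ as $x\downarrow x_i$. Apply Lemma \ref{fluxest} to $-u_n$ between the heights $-2$ and $0$, with $\eta$ small. It gives $1+F(x_i,0)\le2e^{-2}+5\eta<2$, a contradiction.

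So the limit is a single complete solution. By \eqref{Fn} and \eqref{vn}, it has the required walls, signs and phases.
\end{proof}

We say that the data $(X,c_i)$ are of \emph{bounded type} if there is $\delta>0$ such that
\[
\pi+\delta\le|I_i|\le1/\delta\quad\text{and}\quad|c_{i+1}-c_i|\le1/\delta\quad\text{for all }i.
\]
This is automatic when $X$ is finite and its gaps are longer than $\pi$.

\begin{Theorem}[Uniqueness]\label{uniqueness}
Two complete solutions with the same walls, signs and phases coincide, provided that these data are of bounded type.
\end{Theorem}
\begin{proof}
Let $u_1,u_2$ be the solutions. By Proposition \ref{barrier} and Lemma \ref{longwall}, the estimates \eqref{exp} and \eqref{phase} hold for both, with constants independent of $i$. Fix $\varepsilon>0$ and put
\[
v=(u_1-u_2-\varepsilon)_+,\qquad P=\{v>0\},\qquad Y=\frac{\nabla u_1}{W_1}-\frac{\nabla u_2}{W_2}.
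\]
It suffices to show that $P$ is empty. By \eqref{exp}, $|Y|\le Ce^{-\gamma z}$. By \eqref{phase}, for every $\eta>0$ and all large $z$, the set $P$ lies within distance $\eta/2$ of the walls.

\smallskip
\textbf{Step 1: $P$ is thin.}
Consider a wall $x_i$ with $\sigma_i=1$; the other sign is symmetric. For $z\ge z_0(\eta,\varepsilon)$ and $|x-x_i|<\eta$, the graphs of $u_1$ and $u_2+\varepsilon$ are sheets $x=w_1(y,z)$ and $x=w_2(y,z)$, with gradients at most $C\eta$. The region $\{u_2+\varepsilon<y<u_1\}$ between them is $\{w_1<x<w_2\}$. Let $Q$ be its projection to the $(y,z)$-plane, and let $q=w_2-w_1$.

The function $q$ is positive and bounded on $Q$. It vanishes on $\partial Q\cap\{z>z_0\}$, and it tends to $0$ at infinity. By \eqref{weq}, it satisfies $a^{jk}q_{jk}+q_z+b^jq_j=0$ with $|b|\le C\eta$. Fix $\eta$ so small that $e^{-(1-\gamma/2)z}$ is a supersolution. Then $q\le Ce^{-(1-\gamma/2)z}$ on $Q$.

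If $x_i$ is an interior wall, the slice of $Q$ at height $z$ has length at most $Cz$. If $x_i$ is an endpoint of $J$, let $c$ be the phase of the adjacent gap. Then \eqref{bar} gives $q\le Ce^{-|y-c|/C}$ on the unbounded side, so the part of the slice with $|y-c|\ge C'z$ contributes at most $Ce^{-z}$ to $\int q\,dy$. In both cases,
\[
\int_{|x-x_i|<\eta}v(x,z)\,dx=\int_{Q\cap\{z\}}q\,dy\le Cz\,e^{-(1-\gamma/2)z}.
\]
Put $\phi=\arctan v$. We conclude that there is $\beta>0$ such that, for every interval $A$ of length $1$ and every $z\in\R$,
\begin{equation}\label{thin}
e^z\int_{A\cap J}\phi\,|Y|\,dx\le Ce^{-\beta|z|}.
\end{equation}

\smallskip
\textbf{Step 2: the energy vanishes.}
Let $\chi(x)$ be a cutoff that equals $1$ on $[-R,R]$, vanishes outside $[-2R,2R]$, and has $|\chi'|\le1/R$. Test $\Div(e^zY)=0$ with $\chi\phi$. There are no boundary terms at $z=\pm\infty$, by \eqref{thin}. There are none over $\partial J$, because $Y\to0$ there. Since $\langle Y,\nabla u_1-\nabla u_2\rangle\ge|Y|^2$, we get
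\begin{equation}\label{energy}
\int_P\chi\,e^z\frac{|Y|^2}{1+v^2}\le\int|\chi'|\,e^z\phi\,|Y| .
\end{equation}
By \eqref{thin}, the right side is bounded independently of $R$. So $E=\int_Pe^z|Y|^2/(1+v^2)$ is finite.

Fix a large $T$. At height $T$ we have $|u_j-c_i|\le C_T$ on every gap $I_i$ with two interior walls, by \eqref{phase} and the monotonicity of $u_j$ near the walls. Lemma \ref{max} (ii), applied to $\pm u_j$ on intervals of length $2\pi$, then gives $v\le C_T$ on $\{|z|\le T\}\cap\operatorname{supp}\chi'$ for large $R$. By the Cauchy-Schwarz inequality and \eqref{thin}, the right side of \eqref{energy} is at most $C_T(E/R)^{1/2}+Ce^{-\beta T}$. Letting $R\to\infty$ and then $T\to\infty$, we obtain $E=0$.

Hence $\nabla v=0$ almost everywhere, and $v$ is constant. It vanishes at large heights over the gaps, so $P=\varnothing$.
\end{proof}

Finally we allow gaps of length $\pi$, for which there is no barrier $G_i$.

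\begin{Theorem}\label{borderline}
Assume that $X$ has at least three points, and that all its gaps have length at least $\pi$. Then there is a complete solution of \eqref{eq} with walls $X$ and signs $\sigma_i$.
\end{Theorem}
\begin{proof}
Number the walls so that $x_0$ is an interior one, and let $X_n$ consist of the points $(1+1/n)x_i$ with $|i|\le n$. By Theorems \ref{existence} and \ref{uniqueness}, each vector $\ell=(\ell_i)$, indexed by the interior walls $x_i^n$ of $X_n$, determines a solution with walls $X_n$, up to an additive constant. Put
\[
S_i(\ell)=\max_{z\ge0}\big(1-\sigma_iF(x_i^n,z)\big).
\]
The function $S_i$ is continuous. Indeed, when $\ell$ stays bounded, \eqref{exp} and \eqref{phase} hold uniformly. So Step 3 of the proof of Theorem \ref{existence} applies to a convergent sequence of vectors $\ell$, and Theorem \ref{uniqueness} identifies the limit.

\smallskip
\textbf{Step 1: consequences of $S_i\le\delta_i$.}
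Let $\delta_i>0$ be small numbers, independent of $n$, and suppose that $S_i\le\delta_i$ for all $i$. Consider a gap $(a,b)$ of $X_n$ with $a\in X^-$, and let $\delta$ be the larger of the numbers $\delta_i$ at its ends. Apply Corollary \ref{nowall} with $I=(a-C\sqrt\delta,b)$. If $C$ is large in terms of $b-a$, the constant $c$ there is at most $2$. By symmetry, we obtain
\[
|F-F_{X_n}|\le C\sqrt\delta+2e^{-z}
\]
on each gap.

We fix each $\delta_i$ so small, in terms of the lengths of the four nearest gaps of $X$, that the claim in Step 3 of Theorem \ref{structure} applies at every interior wall, with $z_0$ independent of $n$. Then \eqref{wallrate} and Lemmas \ref{rate} and \ref{gradient} give \eqref{exp} on the $i$-th gap, with constants that depend on $i$ but not on $n$ or $\ell$.

For fixed $n$, the estimate \eqref{phase} also holds uniformly in $\ell$. So there is a height $z_*(n)$ at which $|u-\sigma_iG_i-c_i|\le1$ at the midpoints of the gaps, and at which $\sigma_iu_x\ge-C_n$ between the two midpoints adjacent to $x_i^n$. Therefore $\ell_i\ge-L_n$, for a constant $L_n$.

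\smallskip
\textbf{Step 2: choice of $\ell$.}
By Lemma \ref{longwall}, there is $L>L_n$ such that $S_i<\delta_i$ whenever $\ell_i=L$. Send a point $\ell$ of the cube $\{\max_i|\ell_i|\le L\}$ to the point of the cube nearest to $(\ell_i+S_i(\ell)-\delta_i)_i$. This map has a fixed point, by Brouwer's theorem. At a fixed point no $\ell_i$ equals $L$. So $S_i\le\delta_i$ for all $i$, with equality unless $\ell_i=-L$. Step 1 excludes $\ell_i=-L$. Hence $S_i=\delta_i$ for all $i$.

\smallskip
\textbf{Step 3: the limit.}
Let $n\to\infty$ along a subsequence on which the functions $F$ converge. The limit satisfies $|F-F_X|\le Ce^{-\gamma z}$ on each gap. So there is no null line over a gap. The maxima defining $S_i$ are attained at heights that are bounded independently of $n$, and $S_i=\delta_i>0$. So there is no null line over an interior wall either. The lines over the extreme points of $X$ are null. The convex hull of $X$ has length at least $2\pi$, and Proposition \ref{compact} gives the required solution.
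\end{proof}

\section{Examples and consequences}\label{examples}

\subsection{Entire graphs}
By Theorems \ref{structure} and \ref{borderline}, the wall sets of non-planar entire solutions are exactly the sets with mutual distances at least $\pi$ that are unbounded in both directions. The simplest example has $X=b\,\mathbb Z$ with $b>\pi$, and all phases zero. By Theorem \ref{uniqueness}, it is odd about each wall and even about the middle of each gap. It is therefore a periodic entire graph that contains infinitely many vertical lines. Changing the phases by an arbitrary bounded sequence gives an infinite-dimensional family of entire graphs with the same walls, each determined by its phases.

The structure theorem also gives Bernstein theorems whose hypotheses are very weak.

\begin{Corollary}
An entire solution of \eqref{eq} is of the form $u=ax+b$ under either of the following conditions:
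\begin{enumerate}[(i)]
\item $u(x,z)=o(z)$ as $z\to+\infty$, for two distinct values of $x$ that differ by less than $\pi$;
\item $\limsup_{z\to+\infty}u(x,z)/z\ge0$ for every $x$.
\end{enumerate}
\end{Corollary}
\begin{proof}
A non-planar entire solution has gaps of both signs, and in (i) at least one of the two values lies in a gap. Either condition then contradicts \eqref{speed}.
\end{proof}

\subsection{Graphs over strips and half-planes}
Fix $m$ gaps, all longer than $\pi$, and fix the signs. By Theorems \ref{existence} and \ref{uniqueness}, the phases identify the corresponding complete graphs with $\R^m$. For $m=1$ they are the tilted grim reapers. For $m\ge2$, the translations in $y$ and in $z$ act on the phases by two independent vectors, so the graphs modulo translations are parametrized by $\R^{m-2}$. The case of two equal gaps corresponds to the pitchforks of \cite{HMW}.

We end with the solution of the Jenkins-Serrin problem for purely infinite data.

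\begin{Corollary}
A domain carries a complete solution of \eqref{eq} if and only if it is the whole plane, a half-plane bounded by a vertical line, or a vertical strip of width greater than $\pi$. On a strip, equal infinite values on the two sides can always be prescribed. The values $+\infty$ on one side and $-\infty$ on the other can be prescribed if and only if the width is at least $2\pi$.
\end{Corollary}
\begin{proof}
The two boundary values are equal exactly when the number of gaps is odd. The statement now follows from Theorems \ref{structure}, \ref{existence} and \ref{borderline}.
\end{proof}

\end{document}
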